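# STRATONOVICH SYSTEMS: LIPSCHITZ COEFFICIENTS, WONG–ZAKAI APPROXIMATION AND THE CRITICAL MODULUS

Claude

*Autonomous unpublished manuscript*

We study existence and uniqueness for a system of Stratonovich equations driven by a multidimensional Brownian motion. We prove that Lipschitz continuity of the coefficients gives a unique strong solution from every initial point, and that the Wong–Zakai approximations converge to it. No ellipticity or commutation is assumed. For bounded coefficients, the diffusion coefficient may have modulus of continuity $r\sqrt{\log(1/r)}$. In that generality we also obtain a flow of homeomorphisms, a polynomial rate of approximation and the support theorem. Uniqueness can fail for every larger power of the logarithm. The method reduces the coefficient of each noise to 1, one noise at a time, and estimates symmetric integrals by time reversal.

## 1. Introduction.

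Our subject is the equation

$$(1)\qquad X_t=x+\int_0^t b(X_s)\,ds+\int_0^t\sigma(X_s)\,d^\circ W_s$$

in $\mathbb R^d$. Here $W$ is an $m$-dimensional Brownian motion, $\sigma$ has columns $\sigma_1,\dots,\sigma_m$, and $d^\circ$ denotes the symmetric, or Stratonovich, integral. For smooth $\sigma$, this is an Itô equation with drift

$$(2)\qquad b+\frac12\sum_{i=1}^m(D\sigma_i)\sigma_i .$$

Its solution is then the limit of the Wong–Zakai approximations

$$(3)\qquad \dot Y^h_t=b(Y^h_t)+\sigma(Y^h_t)\dot W^h_t,\qquad Y^h_0=x,$$

where $W^h$ interpolates $W$ linearly at the multiples of $h$.

Itô equations and the ordinary equations (3) are both well posed for Lipschitz coefficients. We ask whether (1) is well posed, and whether $Y^h$ converges, under that same assumption. The classical theorems on approximation, support and flows [10, 11, 21, 24] need a locally Lipschitz derivative of $\sigma$, or more. Rough path theory asks for slightly more than two derivatives; see [3].

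The difficulty can be read from (2). If $\sigma$ is of class $C^1$, this drift is only continuous. If $\sigma$ is Lipschitz, it is only defined almost everywhere, and a degenerate diffusion may live on a null set. To our knowledge, the extra derivative has been avoided only in the following situations.

1. The equation can be simplified by a change of variables. With one noise and no drift, $X_t=K_{W_t}(x)$, where $K$ is the flow of $\sigma$; see [5, 22]. Scalar equations with irregular coefficients are treated in [19] and [2].
2. The noise is elliptic. Then Veretennikov's theorem [23] applies to the drift (2). Matsuda and Mayorcas [15] treat elliptic equations with fractional noise; in the Brownian case they assume $\sigma\in C^\gamma$ with $\gamma>1$. In discussing that hypothesis, they describe ellipticity as necessary for Stratonovich equations with Lipschitz coefficients.
3. The initial point is averaged. The theories of Le Jan and Raimond [13] and of Le Bris and Lions [12] allow Sobolev fields. They concern absolutely continuous initial laws, or almost every initial point.

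We answer the question affirmatively, with none of these restrictions.

Our starting point is the method of Coviello and Russo [2] for scalar equations. They reduce the diffusion coefficient to 1 by means of its flow. In the Brownian case they combine this with the reversibility of $W$, and solve the equation without differentiating $\sigma$ in space ([2], Proposition 4.36).

Fields which do not commute cannot be reduced to 1 simultaneously. We therefore reduce them one at a time, and we retain from each reduction only an inequality: the corresponding transition operator has norm at most $e^{Ct}$ on a weighted $L^2$ space. Such inequalities can be multiplied whether or not the fields commute. On the tangent bundle, they bound all moments of the Jacobian of the stochastic flow, integrated in space, in terms of $\|D\sigma\|_\infty$. Morrey's inequality turns this into an estimate at every point. Time reversal then supplies a local expansion of solutions in which no derivative of $\sigma$ appears.

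Several other ingredients are borrowed. The weighted heat estimate is that of Davies [4], and we move it to orbits by transference [1]. Related energy estimates for Stratonovich generators appear in [12]. The use of forward and backward martingales comes from [14]; see also [8, 17]. Controlled processes and sewing come from [7, 9], and a frozen integrand similar to ours is used in [15]. Shaposhnikov [20] deduced uniqueness from an almost Lipschitz flow for equations with additive noise.

Our results are the following.

- For globally Lipschitz coefficients and every $x$, equation (1) has exactly one semimartingale solution, and $Y^h$ converges to it (Theorem 4.9).
- For bounded coefficients, it suffices that $\sigma$ and $b$ have moduli $r\sqrt{\log(1/r)}$ and $r\log(1/r)$. These are the moduli used by Fang and Zhang [6] for Itô equations. Uniqueness then holds among controlled processes, and the solutions form a flow of homeomorphisms (Theorem 4.6).
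- Under these assumptions, (3) converges at a polynomial rate and the Stroock–Varadhan support theorem holds (Theorems 4.7 and 4.8).
- The square root cannot be replaced by a larger power (Proposition 4.11).

Section 2 contains the estimates obtained by time reversal. Section 3 constructs the symmetric integral for controlled processes. Section 4 applies this calculus to (1).

## 2. Notation and basic estimates.

The process $W$ is a Brownian motion for a filtration $\mathbb F=(\mathcal F_t)_{t\ge0}$ satisfying the usual conditions. We write *ucp* for uniform convergence in probability on compact intervals, and $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, always with $2\le p<\infty$. For a process $Z$, we put $Z_{s,t}=Z_t-Z_s$. Throughout, $\tau=t-s$.

DEFINITION 2.1. Let $Z$ be a continuous process with values in $\mathbb R^{d\times m}$. The *symmetric integral* $\int_0^\cdot Z\,d^\circ W$ is the ucp limit, if it exists, of

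$$I^\varepsilon_t=\frac1{2\varepsilon}\int_0^t(Z_s+Z_{s+\varepsilon})W_{s,s+\varepsilon}\,ds .$$

REMARK 2.2. We use the following facts from [18].

1. If $Z$ is adapted, then $\varepsilon^{-1}\int_0^\cdot Z_sW_{s,s+\varepsilon}\,ds$ converges ucp to the Itô integral.
2. For continuous semimartingales $U,V$, the process $\varepsilon^{-1}\int_0^\cdot U_{s,s+\varepsilon}V_{s,s+\varepsilon}\,ds$ converges ucp to $[U,V]$.

Thus Definition 2.1 extends the Stratonovich integral. Symmetric integrals can be stopped and shifted at random times ([2], Lemma 2.12).

LEMMA 2.3. *Let $h>0$ and $N\ge1$. Let $e:C([0,h];\mathbb R^m)\to\mathbb R^d$ be a Borel map such that $e(\omega(h-\cdot))=-e(\omega)$ and*

$$\|e(y+W)\|_p\le a\bigl(1+|y|/\sqrt{Nh}\bigr),\qquad y\in\mathbb R^m .$$

*Put $e_k=e(W_{kh+\cdot})$. Then $\|\sum_{k<N}e_k\|_p\le Ca\sqrt N$, where $C$ depends only on $p,m,d$.*

PROOF. By scaling, take $h=1$. Set $g(y)=Ee(y+W)$ and $\mathcal G_k=\sigma(W_r:r\ge k)$. For $k\le N$, both $\|e_k\|_p$ and $\|g(W_k)\|_p$ are at most $Ca$. With $r_k=E[e_k|\mathcal G_{k+1}]+g(W_{k+1})$, we have

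$$2e_k=\bigl(e_k-g(W_k)\bigr)+\bigl(e_k-E[e_k|\mathcal G_{k+1}]\bigr)+\bigl(g(W_k)-g(W_{k+1})\bigr)+r_k .$$

The first two terms are, respectively, forward and backward martingale differences. By Burkholder's inequality, their sums have norm at most $Ca\sqrt N$. The third term telescopes.

It remains to estimate $r_k$. Let $k\ge1$, condition on $\mathcal G_{k+1}$ and write $y=W_{k+1}$. The path $(W_{k+1-r})_{r\le1}$ is the first part of a Brownian bridge from $y$ to $0$ of duration $k+1$. Its density with respect to the law of a Brownian motion started at $y$ is $D=p_k(\omega(1))/p_{k+1}(y)$, where $p_k$ is the heat kernel. Antisymmetry gives $r_k=-E_y[e(D-1)]$.

With $Z=y/\sqrt{k+1}$, a Gaussian integration yields

$$E_y(D-1)^2=\Bigl(1+\frac1{k(k+2)}\Bigr)^{m/2}e^{|Z|^2/(k+2)}-1\le\frac Ck(1+|Z|^2)e^{|Z|^2/(k+2)} .$$

The vector $Z$ is standard Gaussian, so the Cauchy–Schwarz inequality gives $\|r_k\|_p\le Cak^{-1/2}$ for $k\ge2p$. For smaller $k$, we have $\|r_k\|_p\le Ca$. Summing proves the lemma. □

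Let $G:\mathbb R^m\to\mathbb R^{d\times m}$ be bounded and continuous. Along partitions of $[s,t]$ with vanishing mesh, the sums

$$\sum_k\tfrac12\bigl(G(W_{s,t_k})+G(W_{s,t_{k+1}})\bigr)W_{t_k,t_{k+1}}$$

converge in probability to a limit $J_{s,t}(G)$. Indeed, the left endpoints give Itô sums for $W$. The right endpoints give, up to sign, Itô sums for the reversed process, which is also a semimartingale; see [8, 17].

When $\tau/h$ is an integer, $S^h_{s,t}(G)$ denotes the above sum for the partition of step $h$. We write $J^h_{s,t}(G)$ for the line integral of $G$ along the polygon with vertices $W_{s,s+kh}$, and we set $J^0=J$.

PROPOSITION 2.4. *If $|G(w)|\le a(1+|w|/\sqrt\tau)$ for all $w$, then*

$$(4)\qquad \|S^h_{s,t}(G)\|_p+\|J^h_{s,t}(G)\|_p+\|J_{s,t}(G)\|_p\le Ca\sqrt\tau .$$

*If $|G(w)-G(w')|\le a|w-w'|^\gamma$, with $0<\gamma\le1$, then*

$$(5)\qquad \|S^h_{s,t}(G)-J_{s,t}(G)\|_p+\|J^h_{s,t}(G)-J_{s,t}(G)\|_p\le Cah^{\gamma/2}\sqrt\tau .$$

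PROOF. One step of $S^h$ or $J^h$ is an antisymmetric functional which satisfies the assumption of Lemma 2.3 with constant $Ca\sqrt h$. This bounds the first two terms in (4). Fatou's lemma bounds the third.

For (5), let $e$ be one step of $S^h$ or $J^h$, minus the trapezoidal sum of step $h/n$ over the same interval. This functional is antisymmetric, and it is unchanged if a constant is subtracted from $G$. Moreover,

$$|G(y+w)-G(y)|\le ah^{\gamma/2}(1+|w|/\sqrt h).$$

Hence (4), on an interval of length $h$, gives $\|e(y+W)\|_p\le Cah^{(1+\gamma)/2}$, uniformly in $y$ and $n$. Apply Lemma 2.3 and let $n\to\infty$. □

By conditioning, (4) and (5) extend to $\mathcal F_s$-measurable $G$ and $a$, with $\|a\|_p$ on the right-hand side.

We also recall the sewing lemma [7, 9].

LEMMA 2.5. *Let $\Gamma_{s,t}$ take values in a Banach space. Suppose that*

$$\|\Gamma_{s,t}-\Gamma_{s,u}-\Gamma_{u,t}\|\le a\tau^\lambda,\qquad\lambda>1,$$

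*for $s<u<t$ in some set of times. Then, for every partition of $[s,t]$ with points in that set,*

$$\Bigl\|\sum_k\Gamma_{t_k,t_{k+1}}-\Gamma_{s,t}\Bigr\|\le C_\lambda a\tau^\lambda .$$

*If the set is an interval, these sums converge, as the mesh vanishes, to the increments of a function.*

## 3. Coefficients evaluated at controlled processes.

In this section we assume

$(\mathrm H_0)$ $\quad\sigma$ and $b$ are bounded, and Hölder continuous of every order less than 1.

We take $\gamma\in(3/4,1)$, and time increments have length $\tau\le1$.

3.1. *Freezing the coefficient.* Put $F_x(w)=\sigma(x+\sigma(x)w)$ and

$$A^h_{s,t}(x)=b(x)\tau+J^h_{s,t}(F_x),\qquad A=A^0 .$$

For an adapted process $Y$, put $R_{s,t}=Y_{s,t}-\sigma(Y_s)W_{s,t}$.

DEFINITION 3.1. A continuous adapted process $Y$ is *controlled* if there is $\beta>1/2$ such that, for all $p$ and $T$,

$$\|R_{s,t}\|_p\le C_{p,T}\,\tau^\beta,\qquad s<t\le T .$$

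For instance, $Y$ is controlled if $dY=\sigma(Y)\,dW+c_t\,dt$ with $c$ bounded.

LEMMA 3.2. *For $h\ge0$, we have*

$$(6)\qquad \|A^h_{s,t}(x)-\sigma(x)W_{s,t}\|_p\le C\tau^{(1+\gamma)/2}.$$

*Let $s<u<t$, these times being multiples of $h$ if $h>0$. Suppose that $\|R_{s,u}\|_p\le N\tau^\beta$, with $N\ge1$ and $1/2<\beta\le(1+\gamma)/2$. Then*

$$(7)\qquad \|A^h_{s,t}(Y_s)-A^h_{s,u}(Y_s)-A^h_{u,t}(Y_u)\|_p\le CN^\gamma\tau^{1/2+\beta\gamma}.$$

*The constants depend on the coefficients only through their $C^\gamma$ norms.*

PROOF. Inequality (6) follows from (4), applied to $F_x-\sigma(x)$.

The expression in (7) equals $(b(Y_s)-b(Y_u))(t-u)+J^h_{u,t}(G)$, where

$$G(w)=F_{Y_s}(W_{s,u}+w)-F_{Y_u}(w).$$

This function is $\mathcal F_u$-measurable, and

$$|G(w)|\le C|R_{s,u}|^\gamma+C|Y_{s,u}|^{\gamma^2}|w|^\gamma .$$

Since $\|Y_{s,u}\|_p\le CN\sqrt\tau$, inequality (4) gives the bound

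$$CN^\gamma\bigl(\tau^{1+\gamma/2}+\tau^{1/2+\beta\gamma}+\tau^{(1+\gamma+\gamma^2)/2}\bigr).$$

The middle exponent is the smallest. □

3.2. *Existence of the symmetric integral.*

PROPOSITION 3.3. *If $Y$ is controlled, then $\int_0^\cdot\sigma(Y)\,d^\circ W$ exists. Moreover, along partitions of $[s,t]$ with vanishing mesh,*

$$\sum_kA_{t_k,t_{k+1}}(Y_{t_k})\longrightarrow\int_s^tb(Y_r)\,dr+\int_s^t\sigma(Y_r)\,d^\circ W_r\qquad\text{in every }L^p .$$

PROOF. We work on a bounded time interval. We may suppose $\beta<1$. Choose $\gamma$ so close to 1 that $\beta\le(1+\gamma)/2$ and $2\beta\gamma^2>1$.

By (7) and Lemma 2.5, the sums converge. Write their limit as $\int_s^tb(Y_r)\,dr+M_{s,t}$, with $M_0=0$. Then

$$\|M_{s,t}-J_{s,t}(F_{Y_s})\|_p\le C\tau^{1/2+\beta\gamma},\qquad\|M_{s,t}\|_p\le C\sqrt\tau .$$

In particular, $M$ has a continuous version. We must identify it with the symmetric integral.

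For $\tau\in\varepsilon\mathbb N$, let $\Sigma^\varepsilon_{s,t}$ be the trapezoidal sum of $\sigma(Y)$ against $W$ on $[s,t]$, with step $\varepsilon$. We have $|\sigma(Y_r)-F_{Y_s}(W_{s,r})|\le C|R_{s,r}|^\gamma$. Compare $\Sigma^\varepsilon_{s,t}$ term by term with $S^\varepsilon_{s,t}(F_{Y_s})$, and then use (5). For $\tau\le\delta$, this gives

$$\|\Sigma^\varepsilon_{s,t}-M_{s,t}\|_p\le C\delta\bigl(\delta^{\beta\gamma}\varepsilon^{-1/2}+\delta^{-1/2}\varepsilon^{\gamma/2}+\delta^{\beta\gamma-1/2}\bigr).$$

Fix $\vartheta$ with $1/(2\beta\gamma)<\vartheta<\gamma$, and take $\delta=\varepsilon\lceil\varepsilon^{\vartheta-1}\rceil$. The parenthesis is at most $C\varepsilon^\kappa$, where $\kappa\in(0,1/2)$ does not depend on $p$. Adding over blocks of length $\delta$, we obtain $\|\Sigma^\varepsilon_{s,t}-M_{s,t}\|_p\le C\varepsilon^\kappa$ without the restriction $\tau\le\delta$.

Let $t(a)$ be the first point of $\{a,a+\varepsilon,\dots\}$ which is at least $t$. Then

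$$I^\varepsilon_t=\frac1\varepsilon\int_0^\varepsilon\Sigma^\varepsilon_{a,t(a)}\,da,$$

so $\|I^\varepsilon_t-M_t\|_p\le C\varepsilon^\kappa$. On a grid of mesh $\varepsilon^2$, the maximum of $|I^\varepsilon-M|$ therefore has norm at most $C\varepsilon^{\kappa-2/p}$. This tends to zero if $p$ is large. Between grid points, $I^\varepsilon$ varies by at most $C\varepsilon\sup|W|$, and $M$ is uniformly continuous. Hence $I^\varepsilon\to M$ ucp. □

## 4. On a Stratonovich system with nonsmooth coefficients.

4.1. *The equation and the hypotheses.*

DEFINITION 4.1. A *solution* of (1) is a continuous $\mathbb F$-adapted process $X$ such that $\int_0^\cdot\sigma(X)\,d^\circ W$ exists and (1) holds. It is *strong* if it is adapted to the completed filtration of $W$.

Our main hypothesis is the following.

$(\mathrm H_1)$ $\quad\sigma$ and $b$ are bounded and, for $r=|x-y|\le1$,

$$|\sigma(x)-\sigma(y)|\le Lr\sqrt{\log(e/r)},\qquad|b(x)-b(y)|\le Lr\log(e/r).$$

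It implies $(\mathrm H_0)$. By Osgood's criterion, it also makes (3) well posed. It allows coefficients which are almost nowhere differentiable, such as $\sum_{k\ge1}k^{-1/2}2^{-k}\cos(2^kx)$.

From now on $h\le1$, and

$$\mu=(1+\gamma+\gamma^2)/2 .$$

Thus $\mu>1$, and $\mu\to3/2$ as $\gamma\to1$.

4.2. *Local behavior of solutions.*

PROPOSITION 4.2. *Assume $(\mathrm H_0)$. A continuous adapted process $X$ with $X_0=x$ is a controlled solution if and only if, for every $p$ and all $\tau\le1$,*

$$(8)\qquad\|X_{s,t}-A_{s,t}(X_s)\|_p\le C\tau^\mu .$$

*Under $(\mathrm H_1)$, if $s,t$ are multiples of $h$ and $\tau\le1$, then*

$$(9)\qquad\|Y^h_{s,t}-A_{s,t}(Y^h_s)\|_p\le C\bigl(\tau^\mu+h^{\gamma/2}\sqrt\tau\bigr).$$

*The constants can be chosen to depend only on $p,\gamma,d,m$ and the $C^\gamma$ norms of $\sigma,b$.*

PROOF. If (8) holds, then $X$ is controlled by (6). Since $\mu>1$, the sums in Proposition 3.3 converge to $X_{s,t}$. Hence $X$ is a solution.

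Conversely, let $X$ be a controlled solution. The proof of Proposition 3.3 shows that $\|X_{s,t}-A_{s,t}(X_s)\|_p=O(\tau)$ on $[0,T]$. By (6), the number

$$N=1\vee\sup_{s<t\le T,\ \tau\le1}\tau^{-(1+\gamma)/2}\|R_{s,t}\|_p$$

is finite. Apply (7) and Lemma 2.5 with $\beta=(1+\gamma)/2$. We get

$$\|X_{s,t}-A_{s,t}(X_s)\|_p\le CN^\gamma\tau^\mu .$$

Using (6) again, $N\le C+CN^\gamma$. Since $\gamma<1$, this gives $N\le C$, and (8) follows.

For (9), consider first one step $[s,s+h]$, and put $\zeta=|W_{s,s+h}|$. During this step,

$$|Y^h_{s,r}|\le C(\zeta+h),\qquad|Y^h_{s,r}-\sigma(Y^h_s)W^h_{s,r}|\le C(\zeta+h)^\gamma\zeta+Ch .$$

Inserting these bounds in (3) gives $\|Y^h_{s,s+h}-A^h_{s,s+h}(Y^h_s)\|_p\le Ch^\mu$.

On the grid, $Y^h$ is adapted, and the corresponding number $N$ is finite. The one-step bound, (7) and Lemma 2.5 give

$$\|Y^h_{s,t}-A^h_{s,t}(Y^h_s)\|_p\le CN^\gamma\tau^\mu .$$

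As before, $N\le C$. Finally, (5) allows us to replace $A^h$ by $A$. □

In particular, the increments of $X$ and $Y^h$ have $L^p$ norm at most $C\sqrt\tau$. Kolmogorov's chaining argument then gives

$$(10)\qquad\Bigl\|\sup_{s\le r\le t}\bigl(|X_{s,r}|+|Y^h_{s,r}|\bigr)\Bigr\|_p\le C\sqrt\tau,\qquad\tau\le1 .$$

4.3. *Reduction of each coefficient to 1.* Let $U$ be a smooth complete vector field on a Euclidean space, with flow $K_r$. Let $B$ be a real Brownian motion. The equation $dZ=U(Z)\,d^\circ B$ is solved by $K_{B_t}(z)$. In the coordinate $r$ along the orbit of $z$, its coefficient is 1.

LEMMA 4.3. *Let $\nu(dz)=\rho(z)\,dz$, where $\rho$ is smooth and positive and $|\operatorname{div}(\rho U)|\le\ell\rho$. Then, for nonnegative $f\in L^2(\nu)$,*

$$\|Ef(K_{B_h}(\cdot))\|_{L^2(\nu)}\le e^{\ell^2h/8}\|f\|_{L^2(\nu)},\qquad\|f\circ K_h\|_{L^2(\nu)}\le e^{\ell h/2}\|f\|_{L^2(\nu)} .$$

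PROOF. Consider first the real line, with a weight $w$ such that $|w'|\le\ell w$. Let $g\in C_c^\infty(\mathbb R)$ and $u_t(r)=Eg(r+B_t)$. Then

$$\frac d{dt}\int u_t^2w=-\int(u_t')^2w-\int u_tu_t'w'\le\frac{\ell^2}4\int u_t^2w .$$

Hence $\int u_h^2w\le e^{\ell^2h/4}\int g^2w$. By density, this holds for all $g\in L^2(w)$.

In the general case, Liouville's formula reads

$$\int g(K_rz)\,j_r(z)\,\nu(dz)=\int g\,d\nu,\qquad j_r(z)=\exp\int_0^r\frac{\operatorname{div}(\rho U)}\rho(K_uz)\,du .$$

Since $j_h\ge e^{-\ell h}$, the second assertion follows.

For the first, put $Pf(z)=Ef(K_{B_h}z)$, so that $Pf(K_rz)=Ef(K_{r+B_h}z)$. Fix $z$ and $\eta>0$. The one-dimensional inequality, with weight $j_r(z)e^{-\eta|r|}$, gives

$$\int(Pf)^2(K_rz)\,j_r(z)e^{-\eta|r|}\,dr\le e^{(\ell+\eta)^2h/4}\int f^2(K_rz)\,j_r(z)e^{-\eta|r|}\,dr .$$

Integrate against $\nu(dz)$, use Liouville's formula, cancel the factor $2/\eta$, and let $\eta\to0$. □

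For coefficients in $C_b^\infty$, equation (1) generates a flow of diffeomorphisms $\varphi_{s,t}$; see [11]. The next estimate involves only their first derivatives.

PROPOSITION 4.4. *Let $\sigma,b\in C_b^\infty$, and put $\Lambda=1+\|D\sigma\|_\infty^2+\|Db\|_\infty$. Let $q>d\vee2$ and $\alpha=1-d/q$. Then, for all $x_0,x,y$,*

$$(11)\qquad\int_{|x-x_0|<2}E|D\varphi_{s,t}(x)|^q\,dx\le Ce^{C\Lambda\tau},$$

$$(12)\qquad\|\varphi_{s,t}(x)-\varphi_{s,t}(y)\|_q\le Ce^{C\Lambda\tau}\bigl(|x-y|^\alpha+|x-y|\bigr).$$

*Here $C$ depends only on $q,d,m,\|\sigma\|_\infty$ and $\|b\|_\infty$.*

PROOF. Divide $[s,t]$ into $n$ steps of length $h$. On each step, follow the flow of $\sigma_1$ for time $\Delta W^1$, then that of $\sigma_2$ for time $\Delta W^2$, and so on. Finish the step by following $b$ for time $h$. Let $\psi_n$ be the composition of all these maps.

If $V$ is one of these fields and $K$ is its flow, then $(x,v)\mapsto(K_rx,DK_r(x)v)$ is the flow on $\mathbb R^{2d}$ of

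$$U(x,v)=(V(x),DV(x)v).$$

Its divergence is $2\operatorname{div}V$, which contains no second derivative. Take

$$\rho(x,v)=e^{-(1+|x-x_0|^2)^{1/2}}(1+|v|^2)^{-q-d},\qquad f(x,v)=|v|^q .$$

Then $\nu$ is finite and $f\in L^2(\nu)$. Lemma 4.3 applies with $\ell=\|V\|_\infty+C\|DV\|_\infty$.

The maps composing $\psi_n$ are independent, so the bounds of that lemma multiply:

$$\bigl\|E|D\psi_n(x)v|^q\bigr\|_{L^2(\nu)}\le Ce^{C\Lambda\tau}.$$

Integrating over $|v|\le1$ and $|x-x_0|<2$ proves (11) with $\psi_n$ in place of $\varphi_{s,t}$.

By Taylor's formula, one step of this scheme differs from the exact solution by $O(h)$ in $L^2$, and the mean of the difference is $O(h^{3/2})$. Under these two conditions, Milstein's convergence theorem ([16], Chapter 1, Theorem 1.1) gives a global $L^2$ error $O(h^{1/2})$, locally uniformly in $x$. The constants here depend on higher derivatives, but we only use the convergence $\psi_n\to\varphi_{s,t}$. Weak lower semicontinuity now gives (11).

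Morrey's inequality gives (12) for $|x-y|\le1$. For larger distances, subdivide the segment $[x,y]$. □

4.4. *Existence and uniqueness.* Assume $(\mathrm H_1)$. Let $\sigma_\varepsilon,b_\varepsilon$ be mollifications at scale $\varepsilon\le1$, with a compactly supported kernel. Let $\varphi^\varepsilon$, $\Lambda_\varepsilon$ and $A^{[\varepsilon]}$ be the associated objects.

The $C^\gamma$ norms of these coefficients are bounded uniformly, and $\Lambda_\varepsilon\le C\log(e/\varepsilon)$. The coefficients differ from $\sigma,b$ by at most $C\varepsilon^\gamma$. Hence (4) gives, for $\tau\le1$,

$$(13)\qquad\|A^{[\varepsilon]}_{s,t}(x)-A_{s,t}(y)\|_p\le C\sqrt\tau\,(\varepsilon+|x-y|)^{\gamma^2}.$$

Let $\delta\le1$. Consider deterministic times $s=t_0<\dots<t_n=t\le T$, with all steps at most $\delta$ and all but the last at least $\delta/2$. We call an adapted sequence $(Y_{t_k})$ a *$\delta$-chain* if, for every $p$ and $\gamma$,

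$$(14)\qquad\|Y_{t_k,t_{k+1}}-A_{t_k,t_{k+1}}(Y_{t_k})\|_p\le C_{p,\gamma}\,\delta^\mu .$$

By (8), (9) and (13), the following processes give $\delta$-chains, with constants independent of $\delta$:

- any controlled solution;
- $\varphi^\varepsilon_{s,\cdot}(\eta)$, if $\varepsilon\le\delta^2$ and $\eta$ is $\mathcal F_s$-measurable;
- $Y^h$, if $\delta=\sqrt h$ and the $t_k$ are multiples of $h$.

LEMMA 4.5. *Fix $p$ and $T$. There is $\tau_0>0$ such that, for all $\varepsilon\le1$ and $\tau\le\tau_0$,*

$$(15)\qquad\|\varphi^\varepsilon_{s,t}(x)-\varphi^\varepsilon_{s,t}(y)\|_p\le C\bigl(|x-y|^{1/2}+|x-y|\bigr).$$

*There is also $\kappa\in(0,1/2)$ such that every $\delta$-chain from $s$ to $t\le T$ satisfies*

$$(16)\qquad\|Y_t-\varphi^\varepsilon_{s,t}(Y_s)\|_p\le C\delta^\kappa,\qquad\varepsilon\le\delta^2 .$$

*The constant depends on the chain only through the constants in (14). If $\sigma,b$ are Lipschitz, any $\kappa<1/2$ is allowed.*

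PROOF. Choose $q\ge p$ and $\gamma$ so that $\alpha\mu\ge11/8$. In particular, $\alpha>3/4$. For $\varepsilon\ge\delta^2$, the exponential in (12) is at most $C\delta^{-c\tau}$, for some constant $c$. In the Lipschitz case, we can take $c=0$.

First let $\varepsilon=\delta^2$. By (8), (13) and (14),

$$\|Y_{t_{k+1}}-\varphi^\varepsilon_{t_k,t_{k+1}}(Y_{t_k})\|_p\le C\delta^\mu .$$

The flow property gives

$$(17)\qquad Y_t-\varphi^\varepsilon_{s,t}(Y_s)=\sum_{k<n}\Bigl[\varphi^\varepsilon_{t_{k+1},t}(Y_{t_{k+1}})-\varphi^\varepsilon_{t_{k+1},t}\bigl(\varphi^\varepsilon_{t_k,t_{k+1}}(Y_{t_k})\bigr)\Bigr].$$

The map $\varphi^\varepsilon_{t_{k+1},t}$ is independent of $\mathcal F_{t_{k+1}}$, so (12) applies conditionally to each term. Since $n\le C/\delta$,

$$(18)\qquad\|Y_t-\varphi^\varepsilon_{s,t}(Y_s)\|_p\le C\delta^{\alpha\mu-1-c\tau}.$$

For $\varepsilon<\delta^2$, the process $\varphi^\varepsilon_{s,\cdot}(Y_s)$ is itself a $\delta$-chain. The triangle inequality therefore extends (18) to all $\varepsilon\le\delta^2$. In the Lipschitz case this proves (16), since $\alpha\mu$ can be taken arbitrarily close to $3/2$.

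In general, choose $\tau_0$ with $c\tau_0\le1/16$. For $\tau\le\tau_0$, the bound (18) is at most $C\delta^{1/4}$.

To prove (15), it suffices to consider $r=|x-y|\le1$. Take $\delta=r^2$. If $\varepsilon\ge\delta^2$, then (12) gives the bound $Cr^{-1/8}r^{3/4}\le Cr^{1/2}$. If $\varepsilon<\delta^2$, replace $\varphi^\varepsilon$ by $\varphi^{\delta^2}$ at both points. By (18), this costs at most $C\delta^{1/4}=Cr^{1/2}$.

By composition and conditioning, (15) holds for all $s\le t\le T$, with $1/2$ replaced by some $\kappa_1>0$. If $\delta\le\tau_0/2$, split the chain into at most $2T/\tau_0+1$ subchains of duration at most $\tau_0$. Each has error at most $C\delta^{1/4}$. Identity (17), written for their endpoints, gives (16) with $\kappa=\kappa_1/4$. For $\delta>\tau_0/2$, (16) follows directly from (18). □

THEOREM 4.6. *Assume $(\mathrm H_1)$. For every $x\in\mathbb R^d$, equation (1) has exactly one controlled solution, and this solution is strong. It is given by $X_t=\varphi_{0,t}(x)$, where $(\varphi_{s,t})$ is a jointly continuous flow of homeomorphisms of $\mathbb R^d$.*

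*If the coefficients are also Lipschitz, then, for each $s\le t$, almost surely $\varphi_{s,t}\in W^{1,q}_{\rm loc}$ for all $q<\infty$.*

PROOF. By (16), the family $\varphi^\varepsilon_{s,t}(x)$ is Cauchy in every $L^p$, uniformly in $x$ and in $s\le t\le T$. Call its limit $\varphi_{s,t}(x)$.

Fix $p>4(d+2)$. By (10), (15) and the flow property, the fields $\varphi^\varepsilon_{s,t}(x)$ are locally $1/4$-Hölder in $(s,t,x)$ with values in $L^p$. This holds on $\{\tau\le\tau_0\}$, uniformly in $\varepsilon$. Kolmogorov's criterion shows that they converge there locally uniformly in probability. By composition, they do so for all $s\le t$. Hence $\varphi$ has a continuous version with the flow property.

The inverse of $\varphi^\varepsilon_{s,t}$ is the flow from $T-t$ to $T-s$ for the coefficients $(\sigma_\varepsilon,-b_\varepsilon)$ and the Brownian motion $W_{T-\cdot}-W_T$; see [11]. The inverses therefore converge in the same way. Thus $\varphi_{s,t}$ is a homeomorphism. In the Lipschitz case, (11) is uniform in $\varepsilon$ and passes to the limit.

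Estimate (8) holds for $\varphi^\varepsilon_{0,\cdot}(x)$ and $A^{[\varepsilon]}$, uniformly in $\varepsilon$. By (13), it holds for $X=\varphi_{0,\cdot}(x)$ and $A$. By Proposition 4.2, $X$ is a controlled solution. It is strong by construction.

Any other controlled solution $X'$ gives a $\delta$-chain from $0$ to $t$, for every $\delta$. Letting $\varepsilon\to0$ and then $\delta\to0$ in (16), we obtain $X'_t=\varphi_{0,t}(x)$ almost surely. □

4.5. *The Wong–Zakai approximation.*

THEOREM 4.7. *Assume $(\mathrm H_1)$. For all $p$ and $T$, there are $\theta>0$ and $C$, independent of $x$, such that*

$$\Bigl\|\sup_{t\le T}|Y^h_t-X_t|\Bigr\|_p\le Ch^\theta .$$

*If the coefficients are also Lipschitz, every $\theta<1/4$ is allowed.*

PROOF. We may increase $p$, so let $p>2$. Apply (16) with $\delta=\sqrt h$, and let $\varepsilon\to0$. Together with (10), this gives $\|Y^h_t-X_t\|_p\le Ch^{\kappa/2}$ for every $t\le T$.

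Use this bound on a grid of mesh $\eta=h^\kappa$, and use (10) between its points. The norm of the supremum is at most

$$C\eta^{-1/p}\bigl(h^{\kappa/2}+\eta^{1/2}\bigr)\le Ch^{\kappa(1/2-1/p)} .$$

In the Lipschitz case, take $p$ large and $\kappa$ close to $1/2$. □

We do not claim that the exponent $1/4$ is optimal.

4.6. *The support of the law.* For a Lipschitz path $u:[0,T]\to\mathbb R^m$, let $y^u$ be the solution of $\dot y=b(y)+\sigma(y)\dot u$ with $y_0=x$.

THEOREM 4.8. *Under $(\mathrm H_1)$, the support of the law of $X$ in $C([0,T];\mathbb R^d)$ is the closure of the set of all paths $y^u$.*

PROOF. Theorem 4.7 shows that the support is contained in this closure.

Conversely, fix $u$. Let $h=T/N$ and $t_k=kh$. Write $\Delta_k$ for the increment over $[t_k,t_{k+1}]$. Let $P^h$ be $P$ conditioned on the event

$$|\Delta_kW-\Delta_ku|\le h^2\qquad\text{for all }k<N .$$

This event has positive probability. It therefore suffices to show that $\sup_{t\le T}|X_t-y^u_t|\to0$ in $P^h$-probability.

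Under $P^h$, the successive pieces of $W$ remain independent. Each has density at most $Ch^{-3m/2}$ with respect to Wiener measure. Thus our one-step $L^p$ estimates, which are uniform in the starting point, hold under $P^h$ with an extra factor $Ch^{-3m/(2p)}$.

Write the $k$th piece as the sum of its linear interpolation and a Brownian bridge $B^k$. The bridges are independent of the increments, so conditioning does not affect them.

Divide the step into $n=\lceil h^{-1/2}\rceil$ equal parts. Let $m_k$ be the integral of $F_{X_{t_k}}$ along the resulting closed polygon of $B^k$. The length $l_k$ of this polygon satisfies $\|l_k\|_p\le Ch^{1/4}$.

The law of the bridge is invariant under time reversal, which changes the sign of the integral. Hence the $m_k$ are martingale differences under $P^h$. Since constants integrate to zero along a closed polygon, $|m_k|\le Cl_k\sup|B^k|^\gamma$. Doob's inequality gives

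$$\Bigl\|\max_j\Bigl|\sum_{k<j}m_k\Bigr|\Bigr\|_{L^2(P^h)}\le Ch^{\gamma/2-1/4}\longrightarrow0 .$$

Under $P^h$ we have $|\Delta_kW|\le Ch$. Comparing the two polygons therefore gives

$$\bigl|J^{h/n}_{t_k,t_{k+1}}(F_{X_{t_k}})-m_k-\sigma(X_{t_k})\Delta_kW\bigr|\le Ch^\gamma l_k+Ch\bigl(h+\sup|B^k|\bigr)^\gamma .$$

Combining this with (5) and (8), we find

$$\Delta_kX=b(X_{t_k})h+\sigma(X_{t_k})\Delta_ku+m_k+r_k,$$

where

$$\|r_k\|_{L^1(P^h)}\le Ch^{-3m/(2p)}\bigl(h^\mu+h^{1/2+3\gamma/4}\bigr)+Ch^{\gamma+1/4}.$$

Since $\gamma>3/4$, this is $o(h)$ if $p$ is large.

Thus $(X_{t_k})$ satisfies the summed Euler scheme for $y^u$, up to an error which vanishes uniformly in $P^h$-probability. By the Arzelà–Ascoli theorem and Osgood's uniqueness criterion, sequences with vanishing error converge uniformly to $y^u$. Finally, (10) with large $p$ shows that the maximal oscillation of $X$ within a step tends to zero in $P^h$-probability. □

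4.7. *The Lipschitz case.* Here neither boundedness of the coefficients nor a moment condition on the solution is needed.

THEOREM 4.9. *Let $\sigma$ and $b$ be globally Lipschitz. For every $x\in\mathbb R^d$, equation (1) has exactly one solution which is a semimartingale. This solution is strong, and $Y^h$ converges to it ucp.*

PROOF. Let $L$ be a Lipschitz constant, and let $X$ be a semimartingale solution. Put

$$D=X-x-\int_0^\cdot b(X_s)\,ds-\int_0^\cdot\sigma(X_s)\,dW_s .$$

By Remark 2.2, $D$ is the ucp limit of

$$\frac1{2\varepsilon}\int_0^\cdot\bigl(\sigma(X_{s+\varepsilon})-\sigma(X_s)\bigr)W_{s,s+\varepsilon}\,ds .$$

Write $[X]=\sum_j[X^j,X^j]$. The Cauchy–Schwarz inequality gives

$$|D_{s,t}|\le\frac L2\sqrt{m\tau}\,\bigl([X]_t-[X]_s\bigr)^{1/2}.$$

Hence $D$ has bounded variation, and $[X]=\int_0^\cdot|\sigma(X_s)|^2\,ds$. The same inequality now shows that $D$ is absolutely continuous, with $|\dot D|\le\frac12L\sqrt m\,|\sigma(X)|$.

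This has two consequences. If the coefficients are bounded, then $X$ is controlled. In general, Gronwall's lemma bounds $E\sup_{t\le T}|X_t|^2$ in terms of $L,m,T,|x|,|\sigma(0)|$ and $|b(0)|$.

Suppose the coefficients are bounded. The Itô drifts (2) of the mollified equations are then bounded uniformly in $\varepsilon$. Passing to the limit shows that the solution of Theorem 4.6 is a semimartingale. With Theorem 4.7, this settles the bounded case.

In general, compose the coefficients with the projection onto the ball of radius $n>|x|$. Let $X^n$ be the corresponding solution. Let $X$ be a semimartingale solution of either the original equation or the equation truncated at a larger radius.

Stop $X$ at the minimum of $T$ and its exit time from the ball. From then on, continue it by the flow of the $n$th equation, driven by the shifted Brownian motion. By Remark 2.2, the result is a semimartingale solution of the $n$th equation, so it equals $X^n$. Hence $X=X^n$ until the exit time.

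This proves uniqueness, and it shows that the $X^n$ are consistent. By the uniform moment bound, their exit times tend to infinity. They therefore define a global strong solution.

Finally, the solutions of (3) for the original and truncated coefficients agree until they leave the ball. Theorem 4.7 then gives ucp convergence. □

REMARK 4.10. Let $\sigma$ be of class $C^1$ with bounded derivative. By the stability of covariations under $C^1$ maps ([2], Proposition 2.8), every solution of the Itô equation with drift (2) solves (1). So that equation has pathwise uniqueness for Lipschitz $b$, although its noise may be degenerate and its drift merely continuous.

4.8. *Optimality of the exponent.*

PROPOSITION 4.11. *Let $\theta>1/2$, $d=m=2$ and $b=0$. There is a bounded $\sigma$ with*

$$|\sigma(x)-\sigma(y)|\le Cr\bigl(\log(e/r)\bigr)^\theta,\qquad r=|x-y|\le1,$$

*for which (1), on some filtered probability space, has two controlled solutions starting at $0$ with different laws.*

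PROOF. Let $\lambda$ be smooth on $(0,\infty)$, zero on $[1,\infty)$, and equal to $(\log(1/r))^\theta$ for $r\le e^{-1}$. Put $\sigma(0)=0$ and

$$\sigma_1(x)=\lambda(|x|)(x_1,-x_2),\qquad\sigma_2(x)=\lambda(|x|)(x_2,x_1).$$

On the punctured unit ball, $|D\sigma(x)|\le C(\log(e/|x|))^\theta$. Integration along segments gives the stated modulus. In particular, $(\mathrm H_0)$ holds.

We have $\sigma\sigma^{\mathsf T}=\lambda^2|x|^2I$. The drift (2) equals $(\lambda^2+\frac12|x|\lambda\lambda')x$, which is bounded. Start the classical solution at a point $x$ with $0<|x|<e^{-1}$. It stays in the unit ball. Until it reaches zero,

$$d\log|X|=\lambda\,dB+\bigl(\lambda^2+\tfrac12|X|\lambda\lambda'\bigr)\,dt,$$

where $B$ is a real Brownian motion.

This drift is bounded below. Hence $-\log|X_t|-Ct$ is a local supermartingale, bounded below on bounded time intervals. It cannot tend to $+\infty$ in finite time, so $X$ never reaches zero. Consequently, $X$ is a controlled solution for all times.

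Put $g(x)=(\log(1/|x|))^{1-2\theta}$. On $0<|x|\le e^{-1}$ we have $0<g\le1$, and the generator $\mathcal L$ satisfies

$$\mathcal Lg=(2\theta-1)\Bigl(1+\frac\theta{2\log(1/|x|)}\Bigr)\ge2\theta-1 .$$

The mean exit time from the ball of radius $e^{-1}$ is therefore at most $1/(2\theta-1)$. With $T=2/(2\theta-1)$, we obtain

$$(19)\qquad P\Bigl(\sup_{t\le T}|X_t|\ge e^{-1}\Bigr)\ge\frac12 .$$

Now let $x\to0$. By (10), the laws of $(X,W)$ are tight. In any limit, $X_0=0$, inequality (19) holds, and $W$ is a Brownian motion for the joint filtration.

Estimate (8) also passes to the limit. Indeed, $A^{\tau/N}_{s,t}(X_s)$ is a continuous function of the paths, and by (5) it approximates $A_{s,t}(X_s)$ in $L^p$, uniformly in the law considered. By Proposition 4.2, the limit is a controlled solution starting at zero. The zero process is another one, and it does not satisfy (19). □
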